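\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\KG}{\mathcal{K}_G}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bN}{\bar{\mathbb{N}}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Map}{\operatorname{Map}}

\title[Completely positive shape and the Kasparov groups]
{Completely positive shape and the topology\\ of the Kasparov groups}
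\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{KK-theory, KL-groups, shape theory, universal coefficient theorem}

\begin{document}

\begin{abstract}
Let $G$ be a second countable locally compact group. We prove that every
separable $G$-C*-algebra $A$ is the homotopy colimit in $KK^G$ of a sequence
with compact connecting morphisms. This sequence governs both the topology of
$KK^G(A,B)$ and stable approximate unitary equivalence, uniformly in $B$.
It follows that Kasparov's category is compactly assembled and that the closure
of zero is an ideal of square zero. In particular, for all separable
C*-algebras, nuclear or not, KL-equivalence implies KK-equivalence and the
approximate universal coefficient theorem implies the universal coefficient
theorem.
\end{abstract}

\maketitle

\section{Introduction}

Two $*$-homomorphisms may agree up to unitary equivalence on each finite set,
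with arbitrarily small error, and still have different classes in $KK(A,B)$.
This is recorded by a non-Hausdorff topology on the Kasparov groups.
Dadarlat \cite{Dad05} defined it by means of stable approximate unitary
equivalence of Cuntz pairs. His main theorem says that convergence is then
described by \emph{Pimsner's condition}: $x_k\to x$ if and only if some
$y\in KK(A,C(\bN)\otimes B)$ has $y(k)=x_k$ for all $k$ and $y(\infty)=x$,
where $\bN=\N\cup\{\infty\}$. The Hausdorff quotient is
$KL(A,B)=KK(A,B)/\bar0$. Dadarlat also proved that \emph{nuclear} C*-algebras
which are KL-equivalent are KK-equivalent, and that for nuclear algebras Lin's
approximate universal coefficient theorem (AUCT) \cite{Lin} is equivalent to
the universal coefficient theorem (UCT) of \cite{RS}. These two proofs rest on
the Kirchberg--Phillips classification.

The subject has since developed in two directions. Willett and Yu \cite{WY}
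expressed $KL(A,B)$ and $\bar0$ as the $\varprojlim$ and the $\varprojlim^1$ of
a tower of controlled KK-groups. Total disconnectedness of $KL(A,B)$, which was
the first question of \cite{Dad05}, follows; see \cite{Jai}. In E-theory one
can say more, because the shape theory of \cite{Bla,Dad94} is available.
Carri\'on and Schafhauser \cite{CS} topologized $E(A,B)$, and showed that its
Hausdorff quotient detects E-equivalences and is continuous in $A$; see also
\cite{Car}. Bunke and D\"unzinger \cite{BD} derived such statements from one
structural fact: for a countable discrete group $G$, equivariant E-theory is
\emph{compactly assembled}. They point out that the same is not known for
KK-theory, and to our knowledge this has remained so even for the trivial group.
The two theories differ outside the nuclear setting \cite{Ska}. The methods do
not transfer either, since a semiprojective approximation of $A$ carries no
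completely positive section in general, and an inductive limit of C*-algebras
need not be a homotopy colimit in KK-theory.

In this paper we replace semiprojectivity by convexity. We approximate $A$ by
the universal C*-algebras $A_n$ generated by a completely positive contraction
which is almost multiplicative on a given finite set. The presentation of $A_n$
is not finite. However, two such contractions that are close on the finite set
are joined by a line segment of almost multiplicative maps, and this is all that
KK-theory requires. For every second countable locally compact group $G$ we
obtain a sequence $(A_n)$ with compact connecting morphisms and homotopy colimit
$A$ (Thm.~\ref{shape}). We then show that a sequence of classes
$x_k\in KK^G(A,B_k)$ tends to zero, in Pimsner's sense or in the sense of stable
approximate unitary equivalence, exactly when its restriction to each $A_n$ is
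eventually zero (Thm.~\ref{main}). This extends the main theorem of
\cite{Dad05} to all $G$ and to varying coefficients, and it identifies the basic
neighborhoods of zero as the kernels of restriction along explicit
$*$-homomorphisms. The following consequences hold with no nuclearity or
exactness assumption.

(i) The Kasparov product of two classes in the closure of zero vanishes.
Hence a class which is invertible in $KL^G$ is invertible in $KK^G$
(Thm.~\ref{square}, Cor.~\ref{conservative}).

(ii) A separable C*-algebra satisfies the AUCT if and only if it satisfies the
UCT (Thm.~\ref{auct}).

(iii) The UCT passes to C*-algebras that are approximately dominated, through
completely positive maps, by C*-algebras satisfying it (Thm.~\ref{local}).
For example, it passes to crossed products by Rokhlin actions of compact groups
(Cor.~\ref{rokhlin}).

(iv) $KK^G$ is compactly assembled (Thm.~\ref{assembled}), which settles the
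point left open in \cite{BD}. Moreover $KL^G(-,B)$ is continuous for precisely
those inductive limits that are homotopy colimits (Thm.~\ref{continuity}).

Softened relations go back to Exel \cite{Exe}, universal algebras of completely
positive maps to Kirchberg and Wassermann \cite{KW}, and the description of
KK-theory by completely positive asymptotic morphisms to Houghton-Larsen and
Thomsen \cite{HT}. Our treatment of the group action uses a device of Meyer
\cite{Mey}, and the link with unitary equivalence uses the stable uniqueness
theorem of Gabe and Szab\'o \cite{GS}. Once Theorem~\ref{shape} is known, (i)
and (iv) follow a pattern familiar from phantom maps of spectra \cite{ChS} and
developed abstractly in \cite{BD}; we give the short arguments in full.
We do not remove the UCT from the UHF-embedding theorem of \cite{Dad05}.
That problem is discussed in Section~\ref{questions}.

\section{Softened algebras}\label{soft}

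In this section we construct the algebras $A_n$ and prove that the maps between
them are compact in $KK^G$.

Throughout, $G$ is a second countable locally compact group. A
\emph{$G$-algebra} is a separable C*-algebra with a continuous action of $G$.
All $*$-homomorphisms and completely positive contractions (c.p.c.\ maps)
between $G$-algebras are equivariant. Kasparov products are written as
compositions, and a $*$-homomorphism is identified with its class. We put
$\KG=\K(L^2G)$, with the conjugation action of the left regular representation.
Morita equivalence identifies $A$ with $A\otimes\KG$ in $KK^G$.

We recall some facts from \cite{Kas} and \cite[Sec.~2]{MN}. The category $KK^G$
is triangulated. Its translation functor is the suspension $S$, and $c_0$-direct
sums are countable coproducts. The homotopy colimit $Y$ of a sequence
$Y_1\to Y_2\to\cdots$ is defined by an exact triangle
\begin{equation}\label{triangle}
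\bigoplus_n Y_n\xrightarrow{\,1-s\,}\bigoplus_n Y_n\longrightarrow Y
\xrightarrow{\ \partial\ }\bigoplus_n SY_n,
\end{equation}
where $s$ maps the $n$-th summand to the next one by the connecting morphism.
We write $s$ for $Ss$ as well, so that
\begin{equation}\label{shift}
\partial=s\partial .
\end{equation}
The triangle yields the Milnor sequence
\begin{equation}\label{milnor}
0\to\varprojlim\nolimits^1KK^G(SY_n,B)\to KK^G(Y,B)\to
\varprojlim KK^G(Y_n,B)\to0 .
\end{equation}
The classes that vanish on every $Y_n$ are those of the form $w\partial$.
Finally, suppose that the connecting morphisms are $*$-homomorphisms with
inductive limit $Y_\infty$, and that the maps $Y_n\to Y_\infty$ have c.p.c.\
sections compatible with the connecting maps. Then the system is admissible in
the sense of \cite[Sec.~2.4]{MN}, and $Y_\infty$ is its homotopy colimit.

\begin{definition}
A morphism $f\in KK^G(X,Y)$ is \emph{compact} if, for every sequence $(B_k)$ of
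$G$-algebras and every $y\in KK^G(Y,\bigoplus_kB_k)$, the class $yf$ factors
through $\bigoplus_{k\le N}B_k$ for some $N$.
\end{definition}

The compact morphisms form a two-sided ideal which is stable under suspension.

For a linear map $\sigma$ on a $G$-algebra $D$ and a finite set $\F\subset D$, put
\[
\df_\F(\sigma)=\max_{a,b\in\F}\|\sigma(ab)-\sigma(a)\sigma(b)\|.
\]
A sequence $(\sigma_k)$ is \emph{asymptotically multiplicative} if
$\df_\F(\sigma_k)\to0$ for all $\F$.

\begin{lemma}\label{convex}
Let $\sigma_t=(1-t)\sigma_0+t\sigma_1$, where $0\le t\le1$. Then
\[
\df_\F(\sigma_t)\le\max\{\df_\F(\sigma_0),\df_\F(\sigma_1)\}
+\tfrac14\max_{a\in\F}\|\sigma_0(a)-\sigma_1(a)\|^2 .
\]
\end{lemma}

\begin{proof}
If $\Delta_t=\sigma_t(ab)-\sigma_t(a)\sigma_t(b)$, then
\[
\Delta_t=(1-t)\Delta_0+t\Delta_1
+t(1-t)\bigl(\sigma_0(a)-\sigma_1(a)\bigr)\bigl(\sigma_0(b)-\sigma_1(b)\bigr).
\qedhere
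\]
\end{proof}

Fix $\F$ and $\ep>0$. Consider the pairs $(Y,\sigma)$, where $\sigma:D\to Y$ is
a c.p.c.\ map with $\df_\F(\sigma)\le\ep$ whose range generates the $G$-algebra
$Y$. Their isomorphism classes form a set. Let $\iota:D\to\prod Y$ be the product
of all these maps, and let $D(\F,\ep)$ be the C*-algebra generated by
$\iota(D)$. It is separable, and the action on it is continuous because $\iota$
is equivariant and contractive. Every equivariant c.p.c.\ map $\sigma:D\to Y$
with $\df_\F(\sigma)\le\ep$ determines a unique equivariant $*$-homomorphism
\[
\hat\sigma:D(\F,\ep)\to Y,\qquad \hat\sigma\iota=\sigma .
\]
Here $Y$ need not be separable, nor its action continuous, since one can replace
$Y$ by $C^*(\sigma(D))$. A point-norm continuous path of such maps $\sigma$
induces a homotopy.

An \emph{equivariant pair} on a $G$-Hilbert $B$-module $E$ consists of two
equivariant $*$-homomorphisms $\varphi,\psi$ into $\LL(E)$ whose difference takes
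values in $\K(E)$. Its class $[\varphi,\psi]$ is that of the cycle
$\bigl(E\oplus E^{\mathrm{op}},\varphi\oplus\psi,
\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\bigr)$.
Let $H_B=\ell^2\otimes B$. The next lemma is essentially in \cite{Mey}.

\begin{lemma}\label{pairs}
Every element of $KK^G(Y\otimes\KG,B)$ is the class of an equivariant pair on
$L^2G\otimes H_B$.
\end{lemma}

\begin{proof}
The element is represented by $(L^2G\otimes E,\tilde\rho,1\otimes T)$. Here
$(E,\rho,T)$ is a cycle for $(Y,B)$ with $T$ a $G$-continuous self-adjoint
contraction, and $\tilde\rho(y\otimes k)=k\otimes\rho(y)$. On
$L^2G\otimes E=L^2(G,E)$ define $(T'\xi)(g)=g(T)\xi(g)$. This is a $G$-invariant
odd self-adjoint contraction. For $y\in Y$ the function
$g\mapsto(g(T)-T)\rho(y)$ belongs to $C_b(G,\K(E))$. Since $C_0(G)\KG$ is dense
in $\KG$, the operator $(T'-1\otimes T)\tilde\rho(y\otimes k)$ is compact. We may
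therefore replace $1\otimes T$ by $T'$.

Next add the opposite module, with the zero representation, and pass to the
compact perturbation
\[
\begin{pmatrix}T'&(1-T'^2)^{1/2}\\(1-T'^2)^{1/2}&-T'\end{pmatrix}
\]
of $T'\oplus-T'$. This is an invariant odd self-adjoint unitary. It identifies
the odd part of the module with the even part, which is $L^2G\otimes E$ with its
grading forgotten. The even and odd parts of the representation become an
equivariant pair on that module. Add the zero pair on $L^2G\otimes H_B$. If
$V:E\oplus H_B\to H_B$ is a unitary given by Kasparov's stabilization theorem,
then multiplication by $g\mapsto g(V)$ is an equivariant unitary from
$L^2(G,E\oplus H_B)$ onto $L^2(G,H_B)$, as in \cite{MP}.
\end{proof}

\begin{proposition}\label{key}
If $\sigma:D\to Y\otimes\KG$ is c.p.c.\ and $\df_\F(\sigma)<\ep$, then
$\hat\sigma:D(\F,\ep)\to Y\otimes\KG$ is compact.
\end{proposition}

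\begin{proof}
Represent $y\in KK^G(Y\otimes\KG,\bigoplus_kB_k)$ by an equivariant pair
$(\varphi,\psi)$ on a module $E$. Then $\K(E)$ is the $c_0$-direct sum of the
algebras $\K(EB_k)$. Let $\varphi',\psi'$ be the restrictions of $\varphi,\psi$
to $E'=E\cdot\bigoplus_{k>N}B_k$. Since $(\varphi-\psi)\sigma(a)\in\K(E)$, we can
choose $N$ so that
\[
\tfrac14\|\varphi'\sigma(a)-\psi'\sigma(a)\|^2\le\ep-\df_\F(\sigma),
\qquad a\in\F .
\]
By Lemma~\ref{convex}, the c.p.c.\ maps
$\sigma_t=(1-t)\varphi'\sigma+t\psi'\sigma$ satisfy $\df_\F(\sigma_t)\le\ep$.
They induce a point-norm continuous path of equivariant $*$-homomorphisms
$\hat\sigma_t:D(\F,\ep)\to\LL(E')$ from $\varphi'\hat\sigma$ to
$\psi'\hat\sigma$. The maps $\hat\sigma_t$ and $\hat\sigma_1$ agree modulo
$\K(E')$ on the generating set $\iota(D)$, and hence everywhere. Thus
$(\hat\sigma_t,\hat\sigma_1)$ is a homotopy from
$(\varphi'\hat\sigma,\psi'\hat\sigma)$ to a degenerate pair. So the component of
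$y\hat\sigma$ in $\bigoplus_{k>N}B_k$ is zero.
\end{proof}

Now let $A$ be a $G$-algebra and put $D=A\otimes\KG$; for trivial $G$ this is $A$
itself. Choose increasing finite sets $\F_n\subset D$ with dense union, and
numbers $\ep_n\downarrow0$. Put $A_n=D(\F_n,\ep_n)$, with universal maps
$\iota_n:D\to A_n$. The sequence $(\iota_n)$ is asymptotically multiplicative.
The maps $\iota_m$, $m\geq n$, and $\id_D$ induce surjections
\[
r_{n,m}:A_n\to A_m,\qquad \pi_n:A_n\to D .
\]
We abbreviate $r_{n,n+1}$ to $r_n$, and we also view $\pi_n$ as an element of
$KK^G(A_n,A)$.

\begin{theorem}\label{shape}
The maps $\pi_n$ exhibit $A$ as the homotopy colimit of $(A_n)$ in $KK^G$.
After passing to a subsequence, every connecting map $r_n$ is compact.
\end{theorem}

\begin{proof}
The maps $\iota_n$ define a single c.p.c.\ map
$\iota_\infty:D\to\varinjlim A_n$. It is multiplicative, since
$\df_{\F_n}(\iota_\infty)\le\ep_n$ for all $n$. Its range generates the limit,
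and the map induced by the $\pi_n$ is a left inverse. Hence $\varinjlim A_n=D$.
The $\iota_n$ are compatible c.p.c.\ sections of the $\pi_n$, so $D$ is also the
homotopy colimit.

Fix $n$. We show that $r_{n,m}$ is compact for large $m$. Choose a unit vector
$c\in L^2G$ and define an equivariant isometry
\[
W:L^2G\to L^2G\otimes L^2G,\qquad (W\xi)(g,h)=\xi(g)c(g^{-1}h).
\]
Let $H=\C\oplus L^2G$, with the trivial action on $\C$, and let $e\in\K(H)$ be
the projection onto $\C$. For $0\le t\le\pi/2$ the formula
$W_t\xi=(\cos t)\,\xi\oplus(\sin t)\,W\xi$ defines an equivariant isometry
$L^2G\to L^2G\otimes H$. We obtain a path of $*$-homomorphisms
\[
\theta_t=\id_A\otimes\Ad W_t:D\to D\otimes\K(H)
\]
with $\theta_0(d)=d\otimes e$ and $\theta_{\pi/2}(D)\subset D\otimes\KG$.

The c.p.c.\ maps $\iota_m\otimes\id:D\otimes\K(H)\to A_m\otimes\K(H)$ are
asymptotically multiplicative. Being contractions, they are so uniformly on the
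compact set $\bigcup_t\theta_t(\F_n)$. Thus, for large $m$,
\[
\df_{\F_n}\bigl((\iota_m\otimes\id)\theta_t\bigr)<\ep_n\qquad\text{for all }t.
\]
These maps induce a homotopy of $*$-homomorphisms $A_n\to A_m\otimes\K(H)$. It
starts at $jr_{n,m}$, where $j(x)=x\otimes e$. It ends at a map which factors
through $\hat\sigma:A_n\to A_m\otimes\KG$, where
$\sigma=(\iota_m\otimes\id)\theta_{\pi/2}$. Proposition~\ref{key} shows that
$\hat\sigma$ is compact. Since $j$ is a $KK^G$-equivalence, $r_{n,m}$ is compact.
\end{proof}

From now on we assume that all $r_n$ are compact, and we call $(A_n,r_n,\pi_n)$ a
\emph{soft system} for $A$. Note that $\pi_n=\pi_mr_{m-1}\cdots r_n$ is a product
of arbitrarily many compact morphisms.

\section{Soft systems and approximate unitary equivalence}\label{topology}

In this section we characterize convergence in $KK^G$, and we read off the
structure of the groups $KL^G(A,B)$ from a soft system for $A$.

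We first recall the Cuntz--Thomsen picture from \cite{Tho} and
\cite[Sec.~1]{GS}. When using it we replace $B$ by $B\otimes\K(\ell^2)$, with the
trivial action on the second factor, so that direct sums can be formed inside
$M(B)$. Let $\alpha,\beta$ be the actions on $A,B$. A \emph{cocycle
representation} $\Phi=(\varphi,u)$ consists of a not necessarily equivariant
$*$-homomorphism $\varphi:A\to M(B)$ and a strictly continuous unitary
$\beta$-cocycle $u$ with $\Ad(u_g)\beta_g\varphi=\varphi\alpha_g$. Two of them,
$\Phi=(\varphi,u)$ and $\Psi=(\psi,v)$, form a \emph{Cuntz pair} if
$\varphi-\psi$ and $u-v$ take values in $B$. In that case $u-v$ is norm
continuous. The pair is \emph{anchored} if $((0,u),(0,v))$ is homotopic to the
trivial pair. Anchored pairs are preserved by direct sums and by reversal, and
they represent all elements of $KK^G(A,B)$. The class $[\Phi,\Psi]$ is unchanged
if $\Phi$ is replaced by $\Ad(w)\Phi=(w\varphi w^*,wu_g\beta_g(w)^*)$, where
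$w\in1+B$ is a unitary.

Let $\F\subset A$ be finite, $C\subset G$ compact and $\ep>0$. We say that $\Phi$
and $\Psi$ are \emph{stably $(\F,C,\ep)$-equivalent} if there are a cocycle
representation $\Theta=(\theta,z)$ and a unitary $w\in1+M_2(B)$ such that
\[
\|w(\varphi(a)\oplus\theta(a))w^*-\psi(a)\oplus\theta(a)\|<\ep,\qquad
\|w(u_g\oplus z_g)\beta_g(w)^*-v_g\oplus z_g\|<\ep
\]
for all $a\in\F$ and $g\in C$. The main theorem of \cite{GS} implies that the
members of an anchored pair of class zero are stably $(\F,C,\ep)$-equivalent for
all $(\F,C,\ep)$.

We denote by $j_k$ and $p_k$ the inclusions and the projections of a direct sum.

\begin{theorem}\label{main}
Let $(A_n,r_n,\pi_n)$ be a soft system for $A$, let $(B_k)$ be a sequence of
$G$-algebras, and let $x_k\in KK^G(A,B_k)$ be represented by anchored pairs
$(\Phi_k,\Psi_k)$. The following are equivalent.

{\rm(i)} There is $y\in KK^G(A,\bigoplus_kB_k)$ with $p_ky=x_k$ for all $k$.

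{\rm(ii)} For each compact morphism $f:X\to A$ we have $x_kf=0$ for all large $k$.

{\rm(iii)} For each $n$ we have $x_k\pi_n=0$ for all large $k$.

{\rm(iv)} For each $(\F,C,\ep)$, the representations $\Phi_k$ and $\Psi_k$ are
stably $(\F,C,\ep)$-equivalent for all large $k$.
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii) holds by the definition of compactness, and
(ii)$\Rightarrow$(iii) holds because $\pi_n$ is compact.

(iii)$\Rightarrow$(i) The sums
$y_n=\sum_kj_kx_k\pi_n\in KK^G(A_n,\bigoplus_kB_k)$ are finite, and
$y_{n+1}r_n=y_n$. By \eqref{milnor} there is $y'\in KK^G(A,\bigoplus_kB_k)$ with
$y'\pi_n=y_n$ for all $n$. The class $x_k-p_ky'$ vanishes on every $A_n$, so it
equals $w_k\partial$ for some $w_k\in KK^G(\bigoplus_nSA_n,B_k)$. By
\eqref{shift} we have $\partial=s^k\partial$, and therefore the first $k$
components of $\partial$ are zero. We may thus assume that $w_k$ vanishes on
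$SA_n$ for $n<k$. Define $w\in KK^G(\bigoplus_nSA_n,\bigoplus_kB_k)$ by
\[
wj_n=\sum_{k\le n}j_kw_kj_n .
\]
Then $p_kw=w_k$, as one checks on each summand. Hence $y=y'+w\partial$
satisfies (i).

(i)$\Rightarrow$(iv) Represent $y$ by an anchored pair $(\Phi',\Psi')$. Its
components $\Phi_k'=(\varphi_k',u_k')$ and $\Psi_k'=(\psi_k',v_k')$ form anchored
pairs of class $x_k$. The differences $\varphi'-\psi'$ and $u'-v'$ take values in
the $c_0$-direct sum, and the second is norm continuous. So for large $k$ we have
$\|\varphi_k'(a)-\psi_k'(a)\|<\ep/2$ on $\F$ and
$\|u'_{k,g}-v'_{k,g}\|<\ep/2$ on $C$. The anchored pair
$(\Phi_k\oplus\Psi_k',\Psi_k\oplus\Phi_k')$ has class zero. By \cite{GS} its
members are stably $(\F,C,\ep/2)$-equivalent, by means of some $\Theta_k$.
Replacing $\Phi_k'$ by $\Psi_k'$ in the second member adds an error of less than
$\ep/2$. Therefore $\Phi_k$ and $\Psi_k$ are stably $(\F,C,\ep)$-equivalent, by
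means of $\Psi_k'\oplus\Theta_k$.

(iv)$\Rightarrow$(i) A diagonal argument gives $\Theta_k$ and $w_k$ such that the
difference between $\Ad(w_k)(\Phi_k\oplus\Theta_k)$ and $\Psi_k\oplus\Theta_k$
tends to zero, pointwise on $A$ and uniformly on compact subsets of $G$. These
pairs have classes $x_k$. Together they form a Cuntz pair over
$\bigoplus_kM_2(B_k)$, and we let $y$ be its class.
\end{proof}

We give $KK^G(A,B)$ the group topology in which the subgroups
\[
U_n(A,B)=\{x\in KK^G(A,B):x\pi_n=0\}
\]
form a base at zero, and we put $KL^G(A,B)=KK^G(A,B)/\bar0$.

\begin{theorem}\label{top}
Let $A$ and $B$ be $G$-algebras.

{\rm(a)} This is the unique first countable topology satisfying Pimsner's
condition. It does not depend on the soft system, and for trivial $G$ it is the
topology of \cite{Dad05}. The Kasparov product is jointly continuous.

{\rm(b)} If $f:X\to A$ is compact, then $x\mapsto xf$ has open kernel and
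countable range on $KK^G(A,B)$. A class $x$ lies in $\bar0$ if and only if $xf=0$
for every compact $f$.

{\rm(c)} We have $\bar0\cong\varprojlim^1KK^G(SA_n,B)$, and
$KL^G(A,B)\cong\varprojlim KK^G(A_n,B)$ as topological groups, where the groups
$KK^G(A_n,B)$ are discrete. In particular $KL^G(A,B)$ is a totally disconnected
Polish group.
\end{theorem}

\begin{proof}
(a) The extension $0\to\bigoplus_kB\to C(\bN)\otimes B\to B\to0$ is split by the
constant functions. So Pimsner's condition for $x_k$ and $x$ is condition (i) of
Theorem~\ref{main} for $x_k-x$, while convergence is condition (iii). A first
countable topology is determined by its convergent sequences. If $x_k\to x$ and
$y_k\to y$, then
\[
(y_kx_k-yx)\pi_n=y_k(x_k-x)\pi_n+(y_k-y)x\pi_n
\]
vanishes for large $k$, because $x\pi_n$ is compact.

(b) If the kernel contained no $U_k$, there would be $x_k\in U_k$ with
$x_kf\ne0$. This contradicts (iii)$\Rightarrow$(ii) in Theorem~\ref{main}. The
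description of $\bar0=\bigcap_nU_n$ follows.

For countability it suffices to show that $KK^G(A,B)$ is separable. Let $P$ be
the set of equivariant pairs $(\varphi,\psi)$ for $D=A\otimes\KG$ on
$E=L^2G\otimes H_B$. Give $P$ the weakest topology for which $\varphi(d)\kappa$
and $\varphi(d)-\psi(d)$ are norm continuous for all $d\in D$ and
$\kappa\in\K(E)$. As $D$ and $\K(E)$ are separable, $P$ is separable and
metrizable. A convergent sequence in $P$, together with its limit, is an
equivariant pair over $C(\bN)\otimes B$. Thus the map $P\to KK^G(A,B)$ is
continuous by (a). It is onto by Lemma~\ref{pairs}.

(c) This follows from \eqref{milnor} and (b).
\end{proof}

For trivial $G$, part (c) is a form of the Willett--Yu sequence \cite{WY} in
which the terms of the tower are ordinary Kasparov groups. Because the
coefficients in Theorem~\ref{main} may vary, we also get uniformity in $B$.

\begin{corollary}\label{uniform}
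Fix $A$ and a soft system for it.

{\rm(a)} For each $(\F,C,\ep)$ there is $n$ such that, for every $B$, the members
of any anchored pair with class in $U_n(A,B)$ are stably
$(\F,C,\ep)$-equivalent.

{\rm(b)} For each $n$ there is $(\F,C,\ep)$ such that, for every $B$, any
anchored pair with stably $(\F,C,\ep)$-equivalent members has class in
$U_n(A,B)$.
\end{corollary}

\begin{proof}
Counterexamples to (a) for $n=1,2,\dots$ would satisfy (iii) but not (iv) of
Theorem~\ref{main}. Counterexamples to (b) along an exhausting sequence of
triples $(\F,C,\ep)$ would satisfy (iv) but not (iii).
\end{proof}

\begin{corollary}\label{compactobj}
The following are equivalent: {\rm(i)} $1_A$ is compact; {\rm(ii)} $KK^G(A,B)$ is
discrete for every $G$-algebra $B$; {\rm(iii)} $KK^G(A,B)$ is countable for every
$G$-algebra $B$.
\end{corollary}

\begin{proof}
Theorem~\ref{top}(b) gives (i)$\Rightarrow$(ii), and separability gives
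(ii)$\Rightarrow$(iii). Suppose that for some $n$ we have $U_n(A,B)=0$ for all
$B$. Then $\pi_n$ is an epimorphism in a triangulated category, so it splits and
$1_A$ is compact. Hence, if (i) fails, there are nonzero classes
$x_k\in U_k(A,B_k)$ for all $k$. Replace any subset of them by zero. By
Theorem~\ref{main} the resulting sequence comes from $KK^G(A,\bigoplus_kB_k)$, so
this group is uncountable.
\end{proof}

\section{The closure of zero}

In this section we show that the passage from $KK^G$ to $KL^G$ is a square-zero
extension.

\begin{theorem}\label{square}
If $x\in KK^G(A,B)$ and $y\in KK^G(B,C)$ both lie in the closure of zero, then
$yx=0$.
\end{theorem}

\begin{proof}
Take a soft system for $A$. Since $x\pi_n=0$ for all $n$, we have $x=w\partial$
for some $w\in KK^G(\bigoplus_nSA_n,B)$. By \eqref{shift}, $x=ws\partial$. The
restriction of $ws$ to the summand $SA_n$ is $wj_{n+1}Sr_n$, which is compact.
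By Theorem~\ref{top}(b) it is annihilated by $y$. Direct sums are coproducts, so
$yws=0$, and hence $yx=0$.
\end{proof}

The exponent two is optimal. For the UHF algebra $M_{2^\infty}$, the closure of
zero in $KK(SM_{2^\infty},\C)$ is the whole group
$\mathrm{Ext}(\mathbb Z[1/2],\mathbb Z)\neq0$, by \cite[Thm.~4.1]{Dad05}.

\begin{corollary}\label{conservative}
A class in $KK^G(A,B)$ is invertible if and only if its image in $KL^G(A,B)$ is
invertible. Thus two $G$-algebras are $KL^G$-equivalent if and only if they are
$KK^G$-equivalent. If $KL^G(A,A)=0$, then $A$ is $KK^G$-equivalent to $0$.
\end{corollary}

\begin{proof}
Suppose that $yx=1+z$ and $xy=1+z'$ with $z,z'\in\bar0$. Then $z^2=0$ and
$z'^2=0$, so $yx$ and $xy$ are invertible. Hence $x$ is invertible. If
$1_A\in\bar0$, then $1_A=1_A^2=0$.
\end{proof}

For trivial $G$ and nuclear algebras, the last two assertions are
\cite[Cors.~5.2 and~5.3]{Dad05}. Their E-theory counterparts are in \cite{CS,BD}.

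\section{The UCT and approximate domination}\label{uct}

In this section we prove that the UCT can be verified approximately. The argument
applies to any pair $(\fL,\fN)$ of classes of $G$-algebras with the following
properties. Both classes are closed under $KK^G$-equivalence and suspension, and
$\fN$ is closed under countable direct sums. We have $KK^G(L,N)=0$ for $L\in\fL$
and $N\in\fN$. Finally, every $A$ lies in an exact triangle
\[
L_A\longrightarrow A\xrightarrow{\ \eta\ }N_A\longrightarrow SL_A,
\qquad L_A\in\fL,\quad N_A\in\fN .
\]
For trivial $G$ one can take the algebras satisfying the UCT and the algebras
with zero K-theory \cite{RS}. For general $G$ one can take the localizing
subcategory generated by the compactly induced algebras and the weakly
contractible algebras; this is the pair that underlies the Baum--Connes assembly
map \cite{MN}.

\begin{proposition}\label{test}
A $G$-algebra $A$ belongs to $\fL$ if and only if $KL^G(A,N)=0$ for all
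$N\in\fN$.
\end{proposition}

\begin{proof}
Only sufficiency needs proof. The triangle shows that
$\eta^*:KK^G(N_A,N)\to KK^G(A,N)$ is bijective for all $N\in\fN$. By assumption
$\eta\in\bar0$, so Theorem~\ref{main} gives $y\in KK^G(A,\bigoplus_kN_A)$ with
$p_ky=\eta$ for all $k$. Since $\bigoplus_kN_A\in\fN$, we can write $y=y'\eta$.
Injectivity of $\eta^*$ gives $p_ky'=1_{N_A}$ for all $k$. Hence
$1_{N_A}\in\bar0$. By Corollary~\ref{conservative}, $N_A$ is equivalent to $0$,
and so $A$ is equivalent to $L_A$.
\end{proof}

A separable C*-algebra $A$ satisfies the AUCT if the natural map
$KL(A,B)\to\mathrm{Hom}_\Lambda(\underline K(A),\underline K(B))$ is bijective
for all separable $B$. Here $\underline K$ is total K-theory and $\Lambda$ denotes
the Bockstein operations. The next result removes nuclearity from
\cite[Thm.~5.4]{Dad05}.

\begin{theorem}\label{auct}
For a separable C*-algebra $A$ the following are equivalent.

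{\rm(i)} $A$ satisfies the UCT.

{\rm(ii)} $A$ satisfies the AUCT.

{\rm(iii)} $A$ is KL-equivalent to a separable commutative C*-algebra.

{\rm(iv)} $1_A$ is a limit in $KK(A,A)$ of classes that factor through
C*-algebras satisfying the UCT.

{\rm(v)} $KL(A,B)=0$ for every separable $B$ with $K_*(B)=0$.
\end{theorem}

\begin{proof}
The implication (i)$\Rightarrow$(ii) is \cite[Thm.~4.1]{Dad05}, and
(i)$\Rightarrow$(iii) follows from \cite{RS}. If $K_*(B)=0$, then
$\underline K(B)=0$, so (ii)$\Rightarrow$(v). A constant sequence shows that
(iii)$\Rightarrow$(iv). Suppose that $e_k\to1_A$ as in (iv), and let
$x\in KK(A,B)$ with $K_*(B)=0$. Then $0=xe_k\to x$, which proves (v). Finally
(v)$\Rightarrow$(i) is Proposition~\ref{test}.
\end{proof}

We now give a criterion that is stated in terms of maps instead of classes.

\begin{theorem}\label{local}
Let $A$ be a $G$-algebra. Suppose that for each finite set $\F\subset A$ and each
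$\ep>0$ there are $L\in\fL$, a c.p.c.\ map $\varphi:A\to L$ with
$\df_\F(\varphi)<\ep$, and an asymptotically multiplicative sequence of c.p.c.\
maps $\psi_k:L\to A$ such that
\[
\limsup_{k\to\infty}\|\psi_k\varphi(a)-a\|<\ep,\qquad a\in\F .
\]
Then $A\in\fL$.
\end{theorem}

\begin{proof}
Let $N\in\fN$ and $x\in KK^G(A,N)$. By Proposition~\ref{test} it suffices to show
that $x\pi_n=0$ for each $n$. Tensor the maps in the hypothesis with
$\id_{\KG}$, and approximate the elements of $\F_n\subset D=A\otimes\KG$ by sums
of elementary tensors. This gives $L\in\fL$, a c.p.c.\ map
$\varphi:D\to L\otimes\KG$, and asymptotically multiplicative c.p.c.\ maps
$\psi_k:L\otimes\KG\to D$ such that
\begin{equation}\label{small}
\df_{\F_n}(\varphi)<\ep_n/2,\qquad
\limsup_k\|\psi_k\varphi(a)-a\|^2<2\ep_n\quad(a\in\F_n).
\end{equation}
Let $(L_m)$ be a soft system for $L$, with universal maps $\iota'_m$ and
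connecting maps $r'_{m,l}$. Fix $m$ so large that
$\df_{\F_n}(\iota'_m\varphi)\le\ep_n$, and let $f:A_n\to L_m$ be induced by
$\iota'_m\varphi$.

Since $KK^G(L,N)=KK^G(SL,N)=0$, the tower $(KK^G(L_l,N))_l$ has
$\varprojlim=\varprojlim^1=0$ by \eqref{milnor}. Its structure maps have
countable range, by Theorem~\ref{top}(b). A tower of countable abelian groups
with $\varprojlim^1=0$ satisfies the Mittag-Leffler condition \cite{Gra}. We
apply this to the tower of ranges. The stable images then form a tower of
surjections with limit zero, so they vanish. Thus there is $l>m$ for which the
restriction map $KK^G(L_l,N)\to KK^G(L_m,N)$ is zero.

For large $k$, the map $\psi_k$ induces $\hat\psi_k:L_l\to D$, and our choice of
$l$ gives $x\hat\psi_kr'_{m,l}f=0$. The $*$-homomorphism
$\hat\psi_kr'_{m,l}f:A_n\to D$ is the one induced by $\psi_k\varphi$. By
\eqref{small} and Lemma~\ref{convex}, when $k$ is large the line segment from
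$\psi_k\varphi$ to $\id_D$ consists of maps with $\df_{\F_n}\le\ep_n$. Hence
$\hat\psi_kr'_{m,l}f$ is homotopic to $\pi_n$, and $x\pi_n=0$.
\end{proof}

Recall that $A$ has the lifting property if each c.p.c.\ map from $A$ into a
quotient C*-algebra has a c.p.c.\ lift. Separable nuclear algebras have it, so
the following corollary contains the local UCT theorem of \cite{Dad03}.

\begin{corollary}
Let $A$ be a separable C*-algebra, and let $B_i\subset A$ be C*-subalgebras
satisfying the UCT such that $\operatorname{dist}(a,B_i)\to0$ for all $a\in A$.
Suppose that $A$ has the lifting property, or that each $B_i$ is the range of a
conditional expectation. Then $A$ satisfies the UCT.
\end{corollary}

\begin{proof}
There are c.p.c.\ maps $\varphi_i:A\to B_i$ with $\varphi_i(a)\to a$ for all $a$.
In the first case, lift the $*$-homomorphism $A\to\prod B_i/\bigoplus B_i$ given
by the approximation. In the second case, take the expectations. These maps are
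asymptotically multiplicative. Apply Theorem~\ref{local}, with every $\psi_k$
equal to the inclusion of $B_i$.
\end{proof}

The next statement was known for nuclear algebras \cite{Gar,BS}, and for actions
with the stronger continuous Rokhlin property \cite{Sza}.

\begin{corollary}\label{rokhlin}
Let a second countable compact group $\Gamma$ act with the Rokhlin property on a
separable C*-algebra $A$ that satisfies the UCT. Then $A^\Gamma$ and
$A\rtimes\Gamma$ satisfy the UCT.
\end{corollary}

\begin{proof}
By \cite[Sec.~2]{Gar} there is an asymptotically multiplicative sequence of
c.p.c.\ maps $\psi_k:A\to A^\Gamma$ with $\psi_k(a)\to a$ for $a\in A^\Gamma$.
Apply Theorem~\ref{local} for the trivial group, with $\varphi$ the inclusion of
$A^\Gamma$ in $A$. The diagonal action on $A\otimes\K(L^2\Gamma)$ also has the
Rokhlin property, and its fixed point algebra is $A\rtimes\Gamma$.
\end{proof}

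\section{Homotopy colimits}

In this section we prove that $KK^G$ is compactly assembled, and we determine
when $KL^G$ is continuous in the first variable. Let $Y$ be the homotopy colimit
of an arbitrary sequence $(Y_i)$ in $KK^G$, with morphisms $g_{i,j}:Y_i\to Y_j$
and $g_i:Y_i\to Y$.

\begin{lemma}\label{lift}
Let $f:X\to X'$ and $f':X'\to X''$ be compact.

{\rm(a)} For every $x\in KK^G(X'',Y)$, the class $xf'f$ factors through some
$g_i$.

{\rm(b)} If $x\in KK^G(X',Y_i)$ and $g_ix=0$, then $g_{i,j}xf=0$ for some $j$.
\end{lemma}

\begin{proof}
For any $Z$, the algebraic direct sum $\bigoplus_iKK^G(Z,Y_i)$ is a subgroup of
$KK^G(Z,\bigoplus_iY_i)$. On this subgroup $1-s$ is injective, with cokernel
$\varinjlim KK^G(Z,Y_i)$. The same holds after suspension. We use the triangle
\eqref{triangle}.

(a) The class $\partial xf'$ lies in the algebraic sum and is annihilated by
$1-s$, so it is zero. Hence $xf'$ lifts to some
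$v\in KK^G(X',\bigoplus_iY_i)$. Then $vf$ lies in the algebraic sum, which proves
the claim.

(b) We have $j_ix=(1-s)v$ for some $v\in KK^G(X',\bigoplus_iY_i)$, and $vf$ lies
in the algebraic sum. Thus $xf$ vanishes in $\varinjlim KK^G(X,Y_i)$.
\end{proof}

Following \cite{BD}, an $\infty$-category $\mathbf D$ with countable filtered
colimits is \emph{compactly assembled} if the colimit functor from its countable
ind-objects to $\mathbf D$ has a left adjoint. For countable discrete $G$, Bunke,
Engel and Land \cite{BEL} constructed a stable $\infty$-category
$\mathrm{KK}^G_{\mathrm{sep}}$ with countable colimits whose triangulated
homotopy category is $KK^G$.

\begin{theorem}\label{assembled}
Every stable $\infty$-category $\mathbf D$ with countable colimits whose
triangulated homotopy category is $KK^G$ is compactly assembled. In particular
this holds for $\mathrm{KK}^G_{\mathrm{sep}}$.
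\end{theorem}

\begin{proof}
A soft system for $A$ lifts to a diagram $\N\to\mathbf D$ with colimit $A$. We
claim that the corresponding ind-object is the value of the left adjoint at $A$.
Every countable ind-object can be presented by a sequence $(Y_i)$; let $Y$ be its
colimit. We must show that the map of mapping spectra
\[
\varprojlim_n\varinjlim_i\Map(A_n,Y_i)\longrightarrow
\varprojlim_n\Map(A_n,Y)=\Map(A,Y)
\]
is an equivalence. Consider the map of towers
\[
\bigl(\varinjlim_iKK^G(A_n,Y_i)\bigr)_n\longrightarrow\bigl(KK^G(A_n,Y)\bigr)_n .
\]
By Lemma~\ref{lift}, the structure maps of its kernel are zero, and so is the
composite of any two consecutive structure maps of its cokernel. It therefore
induces isomorphisms on $\varprojlim$ and $\varprojlim^1$. The same is true for
all suspensions of $(A_n)$. The Milnor sequences of the two towers of spectra now
prove the claim.
\end{proof}

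\begin{theorem}\label{continuity}
For every $G$-algebra $B$, the map $KL^G(Y,B)\to\varprojlim KL^G(Y_i,B)$ is
bijective. Suppose that the $g_{i,j}$ are $*$-homomorphisms with inductive limit
$Y_\infty$, and let $h:Y\to Y_\infty$ be a morphism compatible with the maps from
the $Y_i$. Then $KL^G(Y_\infty,B)\to\varprojlim KL^G(Y_i,B)$ is bijective for all
$B$ if and only if $h$ is a $KK^G$-equivalence.
\end{theorem}

\begin{proof}
Let $(A_n,r_n,\pi_n)$ be a soft system for $Y$. By Lemma~\ref{lift}(a), each
$\pi_{n+1}$ can be written as $g_iu$. If $x\in KK^G(Y,B)$ satisfies
$xg_i\in\bar0$ for all $i$, then $x\pi_n=xg_iur_n=0$ by Theorem~\ref{top}(b).
This proves injectivity.

Now let $x_i\in KK^G(Y_i,B)$ be compatible modulo $\bar0$. By
Theorem~\ref{top}(b) and Lemma~\ref{lift}(b),
\begin{equation}\label{indep}
x_iuf=x_ju'f\qquad\text{whenever $g_iu=g_ju'$ and $f$ is compact.}
\end{equation}
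Hence $y_n=x_iur_n$ does not depend on the factorization $\pi_{n+1}=g_iu$, and
$y_{n+1}r_n=y_n$. Choose $x\in KK^G(Y,B)$ with $x\pi_n=y_n$ for all $n$.

Fix $i$. A structure map $v:X\to Y_i$ of a soft system for $Y_i$ has the form
$v'f$, where $f$ is compact and $v'$ is a product of two compact morphisms. Apply
Lemma~\ref{lift}(a) to the homotopy colimit of $(A_n)$ to write $g_iv'=\pi_nw$.
If $\pi_{n+1}=g_ju$, then $g_jur_nw=g_iv'$, and \eqref{indep} gives
\[
xg_iv=y_nwf=x_jur_nwf=x_iv'f=x_iv .
\]
Thus $xg_i-x_i\in\bar0$, which proves surjectivity.

It follows that the map in the second assertion is bijective for all $B$ exactly
when $h$ is invertible in $KL^G$. Now apply Corollary~\ref{conservative}.
\end{proof}

Inductive systems of nuclear C*-algebras are admissible \cite{MN}, so for trivial
$G$ this includes the continuity theorem for $KL$ in \cite{CS}.

\section{Open questions}\label{questions}

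1. Does every separable exact residually finite dimensional C*-algebra embed in
the UHF algebra of type $2^\infty$? This is proved in \cite[Thm.~4.4]{Dad05}
under the UCT, which is also assumed in Schafhauser's AF-embedding theorem
\cite{Sch}. The criteria of Section~\ref{uct} can be used to verify that
hypothesis, but we have not been able to dispense with it.

2. Let $A$ be separable and nuclear, or just exact. Is the range of
$KK(A,\C)\to KK(A_n,\C)$ finitely generated for all $n$? By Theorem~\ref{top}
this is a reformulation of the second question of \cite{Dad05}. It is the only
consequence of the UCT used in the embedding theorem of that paper. We have shown
only that the range is countable.

Finite generation does not follow from compactness alone, as one sees by adapting
the use of Kazhdan projections in \cite{Was}. Let $\Gamma$ be an infinite
residually finite group with property (T), let $A=C^*(\Gamma)$, and let
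$\rho_1,\rho_2,\dots$ be pairwise inequivalent finite dimensional irreducible
representations. Let $M$ be the C*-algebra generated by the representation
$\bar\rho=\bigoplus_i\bar\rho_i$. Let $q\in A\otimes M$ be the image of the
Kazhdan projection under $g\mapsto g\otimes\bar\rho(g)$. The homomorphism
\[
\chi:KK(A,\C)\to K_0(M),\qquad \chi(x)=(x\otimes1_M)[q],
\]
is continuous by Pimsner's condition, and $K_0(M)=KK(\C,M)$ is discrete. So
$\chi$ vanishes on some $U_n$. The rank of $\chi[\rho_j]$ in the representation
$\bar\rho_i$ is $\dim(\rho_j\otimes\bar\rho_i)^\Gamma=\delta_{ij}$. The classes
$[\rho_j]\pi_n$ are therefore linearly independent.

3. Is $KK$ compactly generated? In other words, is it generated as a localizing
subcategory by the algebras described in Corollary~\ref{compactobj}?

\end{document}
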